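\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}

\newcommand{\Lss}{\mathcal{L}^{ss}}
\newcommand{\hG}{\hat{G}}
\newcommand{\LG}{{}^LG}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
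\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\Tate}{Tate}

\begin{document}

\title{Local parameters of generic supercuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split reductive group over a non-archimedean local field of any characteristic. We prove that the semisimple parameter attached by Fargues and Scholze to a generic supercuspidal representation is irreducible. In particular such representations are pure, which answers a question of Gan, Harris and Sawin. There is no hypothesis on the residue characteristic, and no construction of supercuspidal representations is used. The proof is local. We show that a characteristic class on the Hecke stack acts trivially on the Whittaker sheaf, and that as a result relations among excursion operators can be differentiated. Modulo a large prime dividing $q-1$ this forces irreducibility. Modular base change provides such a prime.
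\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field, with residue field of order $q$ and characteristic $p$, and let $G$ be a connected reductive $F$-group. To each irreducible smooth complex representation $\pi$ of $G(F)$, Fargues and Scholze \cite{FS} attach a semisimple parameter
\[ \Lss(\pi): W_F \longrightarrow \LG(\CC). \]
Their construction is $\ell$-adic, but its outcome does not depend on $\ell$ \cite{Sch}. When $F$ has characteristic $p$ it is the parameter of Genestier and Lafforgue \cite{GLa, LH}.

A parameter is \emph{irreducible} if its image lies in no proper parabolic subgroup of $\LG$. Since $\Lss$ is compatible with parabolic induction, only supercuspidal representations can have irreducible parameters. The converse already fails for $\mathrm{Sp}(4)$. The L-parameter of a supercuspidal $\pi$ may be non-trivial on Deligne's $\mathrm{SL}_2$, and then $\Lss(\pi)$ factors through a proper Levi subgroup and has Frobenius eigenvalues of different weights. The local Langlands conjecture predicts that this never happens when $\pi$ has a Whittaker model.

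Gan, Harris and Sawin \cite{GHS} call $\pi$ \emph{pure} if the Frobenius eigenvalues of $\Lss(\pi)$ all have the same weight. For unramified groups other than tori, in positive characteristic and with $q>5$, they proved that a pure, compactly induced supercuspidal representation has a ramified parameter. They observed that purity is hard to verify in any example, and asked whether it holds for all generic supercuspidal representations. Our main result is the following theorem:

\begin{thm}\label{main}
Let $G$ be a quasi-split connected reductive group over a non-archimedean local field $F$, and let $\pi$ be an irreducible generic supercuspidal representation of $G(F)$. Then $\Lss(\pi)$ is irreducible.
\end{thm}

Write $\Ad$ for the action of $\LG$ on the Lie algebra of the derived group of $\hG$. As a consequence, we have:

\begin{cor}\label{corlocal}
Let $G$ be quasi-split and let $\pi$ be an irreducible generic representation of $G(F)$.
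\begin{itemize}
\item[(i)] If $\pi$ is supercuspidal, then $\Ad\circ\Lss(\pi)$ has finite image; in particular $\pi$ is pure if $G$ is semisimple. Unless $G$ is a torus, $\Ad\circ\Lss(\pi)$ is ramified.
\item[(ii)] If the cuspidal support of $\pi$ lies on the Levi subgroup $M$, then ${}^LM$ is, up to conjugacy, a minimal Levi subgroup through which $\Lss(\pi)$ factors.
\item[(iii)] If $G$ and $\Lss(\pi)$ are unramified, then $\pi$ is a constituent of an unramified principal series.
\end{itemize}
\end{cor}

\begin{cor}\label{corglobal}
Let $\Pi$ be a cuspidal automorphic representation of a semisimple group over a global function field. Suppose that at one place the group is quasi-split and $\Pi$ is generic and supercuspidal. Then every parameter attached to $\Pi$ by V.~Lafforgue is irreducible, and $\Pi$ is tempered at all unramified places.
\end{cor}

Some remarks are in order.
\begin{itemize}
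\item The field $F$ may have characteristic $0$ or $p$, the group may be wildly ramified, and $p$ and $q$ are arbitrary. We do not assume that $\pi$ is compactly induced. The theorem applies for instance to $E_8(\mathbb{Q}_2)$, whose supercuspidal representations have not been classified.
\item In Corollary \ref{corglobal} the representation $\Pi$ need not be globally generic.
\item We do not prove that every irreducible parameter comes from a generic representation; see \S\ref{S:questions}.
\end{itemize}

For $\mathrm{GL}(n)$, Theorem \ref{main} follows from the agreement of $\Lss$ with the classical correspondence \cite[Theorem I.9.6]{FS}. Similar comparisons, of global origin, are available for many classical groups; see \cite{DvHKZ} and its references. When $G$ is tame and $p$ does not divide the order of the Weyl group, Cotner and Feng \cite{CF} have determined, in terms of Yu's construction, which supercuspidal representations have irreducible parameters. For general groups in positive characteristic, \cite[\S 9]{GHS} obtains the purity of certain generic representations of depth $0$ from the tameness of their parameters. That argument depends on the structure of tame local systems on $\Gm$. In \cite{HSX} the statement of Theorem \ref{main} is derived from conjectural properties of the correspondence. What is new here is an unconditional proof, uniform in $G$, $F$ and the depth.

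\medskip

The heart of the paper is a statement about modular representations.

\begin{thm}\label{modl}
Let $G$ be quasi-split, absolutely simple and simply connected, with absolute root system $\Phi$. There is a constant $\ell_\Phi$, depending only on $\Phi$, with the following property. Let $\ell>\ell_\Phi$ be a prime dividing $q-1$, and let $\pi$ be an irreducible generic cuspidal representation of $G(F)$ over $\Fbar_\ell$. Then $\Ad\circ\Lss(\pi)$ has no trivial constituent.
\end{thm}

Here is an outline of the proof. Let $\g$ be the Lie algebra of $\hG$ and $T_\g$ the corresponding Hecke operator on $\Bun_G$. From the second Chern class we obtain a natural transformation $c:\mathrm{id}\to T_\g[2]$. It does not commute with Hecke operators: the commutator is supported where two legs collide, and there it is given by the action of $\g$. Thus $c$ behaves like an Atiyah class on the stack of L-parameters. A case of the Casselman--Shalika formula shows that $c$ vanishes on the Whittaker sheaf, and when $\ell\mid q-1$ the representation $\pi$ is a direct summand of that sheaf. It follows that any relation satisfied by excursion operators on $\pi$ may be differentiated. Since these operators are scalars, a first differentiation shows that Frobenius and tame inertia have no unipotent part. A second one shows that the centralizer of the parameter has dimension $0$. The congruence $q\equiv 1$ is used again in the first differentiation, where we need Frobenius to commute with the monodromy.

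Of course $q-1$ may have no large prime factor. We therefore reduce $\pi$ modulo a large prime $r$, base change it to the unramified extension of degree $r$, and lift the result to characteristic $0$. The lift is again generic and supercuspidal, and $q^r-1$ does have a large prime factor.

Several of these ideas come from elsewhere. The action of the determinant class on Satake sheaves goes back to Ginzburg \cite{Gi} and Yun--Zhu \cite{YZ}, and commutation relations like Proposition \ref{leibniz}, on an algebraic curve, appear in the work of Liu and Wang \cite{LW}. A connection on the endomorphisms of the Whittaker sheaf, obtained by other means, is used in the proof of the geometric Langlands conjecture \cite{GLC}. The computation in \S\ref{S:whit} is adapted from Ng\^o--Polo \cite{NP}; see also \cite{FGV}. Primes dividing $q-1$ are the quasi-banal primes of \cite{CHT}. Modular base change is due to Feng \cite{Fe}, following Treumann--Venkatesh \cite{TV}. The idea of combining it with independence of $\ell$ in order to enlarge the residue field is that of Cotner and Feng \cite{CF}.

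\medskip

The paper is organized as follows. In \S\ref{S:FS} we recall what we need from \cite{FS}. The class $c$ is constructed in \S\ref{S:class}, and in \S\ref{S:whit} we show that it vanishes on the Whittaker sheaf. In \S\ref{S:cusp} we prove that cuspidal representations are projective modulo the primes that we use. Theorem \ref{modl} is proved in \S\ref{S:modl}, and Theorem \ref{main} and its corollaries in \S\ref{S:BC}. We end with two questions in \S\ref{S:questions}.

\section{The parametrization of Fargues and Scholze}\label{S:FS}

\subsection{Reduction to simple groups}
A semisimple parameter over $\CC$ is irreducible if and only if its composite with $\Ad$ has no invariant vector. This depends only on its image in the L-group of the simply connected cover $G_{sc}$ of the derived group. The pullback to $G_{sc}(F)$ of a generic supercuspidal representation is a finite sum of irreducible supercuspidal representations \cite{He}, one of which is generic. Moreover $\Lss$ is compatible with this pullback, with products and with Weil restriction \cite[Theorem I.9.6]{FS}. So until \S\ref{SS:cor} we assume that \emph{$G$ is quasi-split, absolutely simple and simply connected}.

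Put $W=W_F$ and $n=\dim G$. Let $U$ be the unipotent radical of a Borel $F$-subgroup. A generic character of $U(F)$ has the form $\psi=\psi_0\circ\chi$, where $\psi_0$ is a non-trivial character of $F$ and $\chi:U\to\Ga$ is an $F$-homomorphism that is non-zero on each absolute simple root group. A representation is \emph{generic} if its $(U(F),\psi)$-coinvariants are non-zero for some such $\psi$. It is \emph{cuspidal} if its proper Jacquet modules vanish. For coefficients of characteristic different from $p$, this is equivalent to having compactly supported matrix coefficients \cite[II.2]{Vi}.

\subsection{The constant $\ell_\Phi$}
Let $\theta$ be the highest coroot of $G$; it is defined over $F$, and is the highest weight of $\g$. Let $\nu$ be the coroot of the highest root, and $V_\nu$ the (quasi-minuscule) representation of $\hG$ with highest weight $\nu$. Put
\[ N=|\mathrm{Aut}(\Phi)|,\qquad D=\sum_{\alpha>0}\langle\alpha,2\theta\rangle,\qquad \kappa=\sum_{\alpha>0}\langle\alpha,\theta\rangle^2. \]
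We choose $\ell_\Phi$ larger than $N$, $\kappa$, $\dim V_\nu$ and $n(3D+1)$. We also take it so large that, in characteristic $\ell>\ell_\Phi$, the Killing form $\langle\ ,\ \rangle$ of $\g$ is non-degenerate, and the tensor powers of $\g$ and $V_\nu$ of degree at most $3$ are semisimple and decompose as in characteristic $0$.

We write $\eta:\one\to\g\otimes\g$ and $\varepsilon:\g\otimes\g\to\one$ for the maps given by the Killing form. If $(e_a)$ and $(e^a)$ are dual bases of $\g$ and $V$ is a representation, we put
\[ \rho: V\longrightarrow \g\otimes V,\qquad v\longmapsto \sum_a e^a\otimes e_av. \]

\subsection{Hecke operators}\label{SS:hecke}
In this subsection and in \S\S\ref{S:class}, \ref{S:whit} and \ref{S:modl}, we take $k=\Fbar_\ell$ with $\ell>\ell_\Phi$ and $q\equiv 1\pmod\ell$. Sheaves have coefficients in $k$. As $\mu_\ell\subset F$, we may and do trivialize Tate twists.

Let $X=\mathrm{Div}^1$. It is proper and cohomologically smooth of dimension $1$. For any small v-stack $Y$, pullback embeds $D(Y\times[*/W])$ as a full subcategory of $D(Y\times X)$ \cite[\S IV.7]{FS}. In particular $H^*(X,k)=H^*(W,k)$ has Betti numbers $1,2,1$. Since $H^2(X,k)\ne0$, the dualizing complex of $X$ is $k[2]$. By Poincar\'e duality, the functor
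\[ M\longmapsto M_{hW}:=R\Gamma(W,M)[2] \]
is left adjoint to the functor that equips a complex with the trivial action of $W$. It has cohomological amplitude $[-2,0]$, and is the homology of $W$. We write $\iota:M\to M_{hW}$ for the unit of the adjunction.

For a finite set $I$, we refer to the factors of $X^I$ as legs. To a representation $V$ of $(\LG)^I$, geometric Satake \cite[Chapter VI]{FS} attaches a sheaf $\CS_V$ on the Hecke stack with legs in $X^I$. It is perverse and universally locally acyclic over $\Bun_G\times X^I$. We always use the global Hecke stack, we write $*$ for convolution, and we put $\delta=\CS_\one$. Fusion gives isomorphisms
\begin{equation}\label{fusion}
\CS_V*\CS_{V'}\cong\CS_{V\boxtimes V'}\cong\CS_{V'}*\CS_V,
\end{equation}
which are the obvious ones where the legs are disjoint, and which restrict on the diagonal to the commutativity constraint. The kernel $\CS_V$ defines the Hecke operator
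\[ T_V: D(\Bun_G)\longrightarrow D(\Bun_G\times[*/W^I])\subset D(\Bun_G\times X^I). \]
These operators preserve admissibility and are compatible with merging legs \cite[\S IX.2]{FS}. After forgetting the action of $W^I$, the functor $T_V$ depends only on the restriction of $V$ to the diagonal.

We regard a smooth representation of $G(F)$ as a sheaf on $\Bun_G$, by extension by zero from the open substack $[*/G(F)]$. If $\pi$ is irreducible, the definition of $\Lss(\pi)$ gives
\begin{equation}\label{exc}
\varepsilon\circ(w,1)\circ\eta=\tr\Ad(\Lss(\pi)(w))\qquad(w\in W)
\end{equation}
as endomorphisms of $\pi$. For every $\ell\neq p$ the operator on the left is defined integrally, so these traces are compatible with reduction modulo $\ell$.

\section{A characteristic class on the Hecke stack}\label{S:class}

\subsection{Morphisms of degree at most two}
Let $I$ be $\{1\}$ or $\{1,2\}$, and add a further leg $0$. Let $\Delta_i$ be the locus where the legs $0$ and $i$ coincide, and $X^\circ$ the complement of the $\Delta_i$. By local acyclicity, $\Delta_i^!\CS=\Delta_i^*\CS[-2]$ for every Satake sheaf $\CS$. Hence a morphism $f:\Delta_i^*\CS\to\Delta_i^*\CS'$ has a Gysin morphism $\Gys_i(f):\CS\to\CS'[2]$.

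\begin{lemma}\label{ext}
(a) For representations $V,V'$ of $(\LG)^I$ and $j\le1$, we have
\[ \Hom(\CS_{\one\boxtimes V},\CS_{\g\boxtimes V'}[j])=0. \]

(b) Let $I=\{1\}$. A morphism $\CS\to\CS'[2]$ between Satake sheaves which vanishes over $X^\circ$ equals $\Gys_1(f)$, for a homomorphism $f$ of representations of the diagonal $\LG$. If $\CS$ and $\CS'$ are as in (a), then $f$ is unique.
\end{lemma}

\begin{proof}
There are no morphisms of negative degree between Satake sheaves, over any base. In degree $0$ the morphisms are those of the Satake category, by \cite[Proposition VI.7.2]{FS} and the connectedness of $\Bun_G$. So the morphisms with support on $\bigcup\Delta_i$ live in degrees $\ge2$, and when $I=\{1\}$ those of degree $2$ are given by the $f$ in (b).

The Weyl module $\g$ is simple, so $\CS_\g$ is the perverse $*$-extension from its open Schubert cell. Its costalk at the origin therefore lies in degrees $\ge2$. Over $X^\circ$ the Grassmannian is a product, so the groups in (a) vanish over $X^\circ$. Both assertions now follow from the long exact sequence of cohomology with supports.
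\end{proof}

\subsection{The class $e$}
Let $Y$ be a small v-stack, $x\in X(Y)$, and $\CE\dashrightarrow\CE'$ a modification of $G$-bundles at $x$. Restrict $\CE$ and $\CE'$ to the untilt given by a second point $x'\in X$. We obtain two $G$-torsors on $Y\times X$, identified away from the graph of $x$. The difference of the second Chern classes of their adjoint bundles thus has a canonical lift
\[ e(\CE\dashrightarrow\CE')\in H^4_{\{x'=x\}}(Y\times X,k)=H^2(Y,k). \]
This class has three properties.
\begin{itemize}
\item[(e1)] It is additive under composition of modifications at $x$.
\item[(e2)] It does not change if $\CE$ and $\CE'$ are modified in the same way at a leg disjoint from $x$. This is excision.
\item[(e3)] If the modification is induced, through $\theta$, by a modification of line bundles $L\to L(x)$, then
\[ e=-\kappa m\,\bigl(2c_1(L|_x)+c_1(\CO(x)|_x)\bigr) \]
for a constant $m\in k^\times$.
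\end{itemize}
For (e3), note that the second Chern class in question is $-\kappa\,c_1(L)^2$. The formula follows, where $m\in H^2_\Delta(X\times X,k)=k$ is the first Chern class with supports of $\CO(x)|_{x'}$. For a fixed geometric point $x$ we have $\CO(x)\cong\CO(1)$, and
\begin{equation}\label{c1}
c_1(\CO(1)|_{x'})\neq0\quad\text{in } H^2(X,k).
\end{equation}
Indeed $\CO(1)$ is obtained by twisting Frobenius by a uniformizer $\varpi$. So this class is, up to sign, the cup product of the degree $W\to\ZZ$ with the Kummer class of $\varpi$, which is non-zero by local class field theory. Hence $m\ne0$.

Cup product with $e$ gives morphisms $e_V:\CS_V\to\CS_V[2]$ on the Hecke stack with one leg. They are natural in $V$, and by (e1) we have $e_{V\otimes V'}=e_V*1+1*e_{V'}$.

\subsection{The Leibniz rule}
Let $b$ be a morphism, of any degree, between Satake sheaves on the leg $0$. For a representation $V$ of $(\LG)^I$ we use \eqref{fusion} to define the commutator
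\[ [b,V]=b*\CS_V-\CS_V*b. \]

\begin{prop}\label{leibniz}
There is a morphism $c:\delta\to\CS_\g[2]$ with the following property. Let $V=\boxtimes_{i\in I}V_i$, where each $V_i$ is a tensor power of $\g$, and let $\rho_i$ denote $\rho$ applied to $V_i$. Then
\begin{equation}\label{E:leibniz}
[c,V]=\sum_{i\in I}\Gys_i(\rho_i):\ \CS_{\one\boxtimes V}\longrightarrow\CS_{\g\boxtimes V}[2].
\end{equation}
\end{prop}

\begin{proof}
Take first $I=\{1\}$. By (e2) the commutator $[e_\g,V]$ vanishes over $X^\circ$, so it is a Gysin morphism. Its restriction to the diagonal is then a multiple of the self-intersection class of the diagonal in $H^2(X,k)$. That class is zero, since its integral is the Euler characteristic $1-2+1$ of $X$ (by the Lefschetz--Verdier formula \cite[\S 4]{HKW}). Thus on the Hecke stack with one leg, the commutativity constraint carries $e_\g*1$ to $1*e_\g$.

Consider the linear functor $P(V)=\Hom(\delta,\CS_V[2])$. By duality $e_\g$ is an element of $P(\End\g)$. By the previous paragraph, additivity and naturality for the bracket $\g\otimes\g\to\g$, this element is killed by $P(\partial)$, where
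\[ \partial:\End\g\to\Hom(\g\otimes\g,\g),\qquad(\partial f)(v,v')=f[v,v']-[fv,v']-[v,fv']. \]
These representations are semisimple, and $\ker\partial=\ad\g$ because the Killing form is non-degenerate. So $e_\g=\ad(c)$ for a unique $c\in P(\g)$. Each of $c$ and $e_\g$ is obtained from the other by convolving with $\CS_\g$ and composing with morphisms of the Satake category, all on the leg $0$. Hence $[c,V]$ vanishes over $X^\circ$, and it vanishes identically only if $[e_\g,V]$ does.

By Lemma \ref{ext} we have $[c,V]=\Gys_1(\rho'_V)$ for a unique $\rho'_V:V\to\g\otimes V$, natural in $V$. From the definition,
\begin{equation}\label{E:der}
[c,V\boxtimes V']=[c,V]*\CS_{V'}+\CS_V*[c,V'].
\end{equation}
Merging the legs $1$ and $2$ gives $\rho'_{V\otimes V'}=\rho'_V\otimes1+1\otimes\rho'_{V'}$. So $\rho'_\g$ is an invariant element of $\g\otimes\ker\partial$, that is, a scalar multiple of $\rho$.

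We claim that the scalar is non-zero; it is enough to see that $[e_\g,\g]\neq0$. Pull back along the map from $X\times X$ to the Hecke stack given by $\CO\to\CO(x_0+x_1)$ and $\theta$. This map lands in the open Schubert cell, where $\CS_{\g\boxtimes\g}$ is invertible and the convolution maps are isomorphisms. The two terms of the commutator become cup products with the classes $e$ of $\CO\to\CO(x_0)$ and of $\CO(x_1)\to\CO(x_0+x_1)$. By (e3) these differ by $2\kappa m\,c_1(\CO(x_1)|_{x_0})$, which is non-zero by \eqref{c1}.

Rescale $c$ so that $\rho'_\g=\rho$. The general case of \eqref{E:leibniz} follows from \eqref{E:der}.
\end{proof}

For $B\in D(\Bun_G)$ we write $c_B:B\to T_\g B[2]$ for the induced morphism on $\Bun_G\times X$. It is natural in $B$.

\section{The Whittaker sheaf}\label{S:whit}

Let $\CW\in D(\Bun_G)$ be the sheaf given by $\cInd_{U(F)}^{G(F)}\psi$. We have $\Bun_U=[*/U(F)]$ by \cite[Proposition II.2.5]{FS}, and $\CW$ is the $!$-pushforward of the local system $\psi$ along $\Bun_U\to\Bun_G$. The goal of this section is:

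\begin{prop}\label{flat}
$c_\CW=0$.
\end{prop}

\subsection{A case of the Casselman--Shalika formula}
Fix a geometric point of $X$. Let $B^+$ be the completed local ring of the curve at the corresponding divisor, and $t$ a uniformizer. In the affine Grassmannian $\Gr=LG/L^+G$, with origin $o$, let $S_\mu=LU\cdot t^\mu$.

Gluing defines a homomorphism $L\Ga/L^+\Ga\to\Bun_{\Ga}=[*/F]$. The pullback of $\psi_0$ is a multiplicative local system $\Psi$. Over $\Aone=t^{-1}B^+/B^+$ the underlying $F$-torsor is $H^0(\CO(1))\to\Aone$. Its total space is a perfectoid open disc \cite[\S II.2]{FS}, whose compactly supported cohomology is one-dimensional. The group $F$ acts trivially on it, since $R\Gamma_c(\Aone,k)\neq 0$. Thus
\begin{equation}\label{AS}
R\Gamma_c(\Aone,\Psi)=0.
\end{equation}
Let $\CF$ be the extension by zero to $\Gr$ of the local system $\chi^*\Psi$ on $S_0$. For $V$ self-dual, the stalk of $\CF*\CS_V$ at $g$ is $R\Gamma_c(S_0,\chi^*\Psi\otimes g_*\CS_V)$. The complex $\CF*\CS_V$ is equivariant under $LU$ against $\chi^*\Psi$.

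\begin{lemma}\label{CS}
(a) For any $V$, the complex $\CF*\CS_V$ vanishes on $S_\mu$ unless $\mu$ is dominant.

(b) $\CF*\CS_{V_\nu}$ vanishes on $S_0$.

(c) $\CF*\CS_\g$ vanishes on $S_0$.
\end{lemma}

\begin{proof}
(a) Suppose $\langle\alpha,\mu\rangle<0$ for a simple root $\alpha$. Then $U_\alpha(t^{-1}B^+)$ fixes $t^\mu$, and $\chi^*\Psi$ is pulled back from its quotient $\Aone$. If $K$ is the stalk at $t^\mu$, equivariance gives $K\otimes k\cong K\otimes\Psi$ on $\Aone$. So $K=0$ by \eqref{AS}.

(b) The support of $\CS=\CS_{V_\nu}$ is $\Gr_\nu\cup\{o\}$. Put $d=\dim\Gr_\nu$ and $Z=S_0\cap(\Gr_\nu\cup\{o\})$. The cell $\Gr_\nu$ is the union of the Iwahori orbits of the points $t^{\pm\beta^\vee}$, for $\beta$ a positive long root. (All roots are long if $\Phi$ is simply laced.) We have $|\langle\alpha,\beta^\vee\rangle|\le1$ for every root $\alpha\neq\pm\beta$. Hence the orbit of $t^{\beta^\vee}$ is $L^+U\cdot t^{\beta^\vee}$, which does not meet $S_0$. The orbit of $t^{-\beta^\vee}$ is
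\[ L^+U\cdot\{u_{-\beta}(tb)\,t^{-\beta^\vee}: b\in\Aone\}, \]
and has dimension $d/2+1-\mathrm{ht}(\beta^\vee)$. The points with $b=0$ lie in $S_{-\beta^\vee}$. For $b\ne0$, a calculation in $\mathrm{SL}_2$ gives $u_{-\beta}(tb)t^{-\beta^\vee}=u_\beta(t^{-1}b^{-1})\,o$ in $\Gr$. Therefore
\[ Z\setminus\{o\}=\bigsqcup_\beta C_\beta,\qquad C_\beta=L^+U\cdot u_\beta(t^{-1}\Gm)\,o. \]
It follows that $\chi$ induces a map $a:Z\to\Aone$. It vanishes on $C_\beta$ unless $\beta$ is simple. If $\beta$ is simple, $a:C_\beta\to\Gm$ is an iterated $\Aone$-bundle of relative dimension $d/2-1$.

Put $\mathcal{A}=a_!(\CS|_Z)$ and let $s$ be the number of long simple roots. We have just seen that $\mathcal{A}|_{\Gm}=k^s[2]$. By geometric Satake, $R\Gamma_c(\Aone,\mathcal{A})$ is the zero weight space of $V_\nu$, which is $k^s$ in degree $0$. By adjunction we get a morphism $\mathcal{A}\to k^s[2]$ to the constant sheaf, inducing an isomorphism on $R\Gamma_c$. Now $a^{-1}(0)\setminus\{o\}$ has dimension $<d/2$, and the stalk of $\CS$ at $o$ lies in negative degrees. So $H^0_c(a^{-1}(0),\CS)=0$, and $H^0_c(\Gm,\mathcal{A})\to H^0_c(\Aone,\mathcal{A})$ is surjective, hence bijective. Our morphism is thus an isomorphism over $\Gm$. Its cone is supported at $0$ and has no cohomology, so $\mathcal{A}$ is constant. By \eqref{AS}, the stalk $R\Gamma_c(\Aone,\mathcal{A}\otimes\Psi)$ of $\CF*\CS$ at $o$ vanishes.

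(c) The stalk of $\CF*\CS*\CS$ at $o$ is $R\Gamma_c(\Gr,(\CF*\CS)\otimes\CS)$. By (a) and (b), only $S_\nu\cap\Gr_\nu=L^+U\cdot t^\nu$ contributes. This is an iterated $\Aone$-bundle on which both factors are constant. The stalk of $\CF*\CS$ at $t^\nu$ is one-dimensional, because $S_{-\nu}$ meets the support of $\CS$ in one point. So the stalk of $\CF*\CS_{V_\nu\otimes V_\nu}$ at $o$ is one-dimensional. But $\one\oplus\g$ is a direct summand of $V_\nu\otimes V_\nu$, and $\one$ accounts for this dimension.
\end{proof}

\subsection{Proof of Proposition \ref{flat}}
As $\CS_\g$ is self-dual, $c_\CW$ corresponds by adjunction to a morphism $T_\g\CW\to\CW[2]$ induced by a morphism of kernels $\CS_\g\to\delta[2]$. We show that every morphism of kernels of this form acts by zero on $\CW$.

Let $\mathcal{Y}$ be the stack classifying a point $x\in X$, a $U$-bundle $\CE_U$, and a modification $\CE$ at $x$, bounded by $\theta$, of the induced $G$-bundle. The morphism in question is the $!$-pushforward to $\Bun_G\times X$ of a morphism $\psi\otimes\CS_\g\to\psi\otimes\delta[2]$ on $\mathcal{Y}$.

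Let $R$ be the sum of the fundamental Weyl modules of $G$, and $v\in R$ a sum of highest weight vectors, both defined over $F$. The stabilizer of $v$ is $U$. Fix a large integer $j$, and let $\CM\to\Bun_G\times X$ be the Banach--Colmez space of sections of $R_\CE(jx)$. Let $\CM_0\subset\CM$ be the closed subspace of sections with no pole at $x$. The vector $v$ gives a factorization
\[ \mathcal{Y}\overset{f}{\longrightarrow}\CM\longrightarrow\Bun_G\times X. \]
The complex $f_!(\psi\otimes\delta)$ is supported on $\CM_0$. It is therefore enough to show that $f_!(\psi\otimes\CS_\g)$ vanishes on $\CM_0$.

Take a geometric point of $\CM_0$ whose fibre is non-empty, and a point $(x,\CE_U,\CE)$ of that fibre. After trivializing $\CE_U$ on the formal disc, $\CE$ is given by a point $g$ of some $S_\mu$. The section has no pole exactly when $\langle\omega,\mu\rangle\le0$ for all fundamental weights $\omega$. So either $\mu=0$ or $\mu$ is not dominant. The section determines $\CE_U$ away from $x$, so the points of the fibre are obtained by modifying $\CE_U$ at $x$. These modifications are parametrized by $S_0$, and there the local system $\psi$ becomes $\chi^*\Psi$. The stalk of $f_!(\psi\otimes\CS_\g)$ is thus the stalk of $\CF*\CS_\g$ at $g$. It vanishes by Lemma \ref{CS}. \qed

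\section{Cuspidal representations modulo $\ell$}\label{S:cusp}

In this section $k=\Fbar_\ell$, where $\ell>\ell_\Phi$ is any prime different from $p$.

\subsection{Finite $\ell$-subgroups}\label{SS:torsion}
Consider a semisimple group with root system $\Phi$ or its dual, over a separably closed field of characteristic $\neq\ell$, and a finite $\ell$-subgroup $Q$. As $\ell$ does not divide the order of the Weyl group, $Q$ lies in a torus, its centralizer is a Levi subgroup, and the connected center $S$ of that Levi subgroup contains $Q$ \cite{St}. A group of (possibly semilinear) automorphisms preserving $Q$ acts on $X_*(S)$ through a subquotient of $\mathrm{Aut}(\Phi)$, hence through a group of order dividing $N$.

\begin{lemma}\label{torsion}
Let $Q\subset G(F)$ be a non-trivial finite $\ell$-subgroup. Then $q^N\equiv1\pmod\ell$. If $q\equiv1\pmod\ell$, the centralizer of $Q$ in $G(F)$ has non-compact center.
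\end{lemma}

\begin{proof}
The torus $S$ is defined over $F$, and $X_*(S)\otimes\mu_\ell$ has a non-zero Galois invariant. Applying the $N$-th power of Frobenius gives the first claim. If $q\equiv1$, then $X_*(S)/\ell$ has a non-zero invariant under a group of order prime to $\ell$. So does $X_*(S)$, and $S$ contains a non-trivial split torus.
\end{proof}

We shall use the Brauer homomorphism (cf.\ \cite{TV}). Let a finite $\ell$-group $Q$ act on a locally profinite group $\mathcal{G}$, preserving an open pro-$p$ subgroup $K$. Write $\CH(\mathcal{G},K)$ for the Hecke algebra over $k$. Then restriction of functions
\begin{equation}\label{Br}
\mathrm{Br}:\CH(\mathcal{G},K)^Q\longrightarrow\CH(\mathcal{G}^Q,K^Q)
\end{equation}
is a surjective ring homomorphism, whose kernel is spanned by transfers from proper subgroups of $Q$. Indeed $H^1(Q,-)$ is trivial on pro-$p$ groups, so the fixed cosets and double cosets are those of $\mathcal{G}^Q$, and all other orbits have cardinality divisible by $\ell$.

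We shall also use the main theorem of \cite{DHKM1}: for a reductive group over a local field, $\CH(\mathcal{G},K)$ is finite over its center, which is a finitely generated $k$-algebra, and subrepresentations of finitely generated smooth representations are finitely generated.

\subsection{Projectivity}

\begin{prop}\label{proj}
Suppose that $q\equiv1$ or $q^N\not\equiv1\pmod\ell$. Then every irreducible cuspidal $k$-representation $\pi$ of $G(F)$ is projective and injective. If $\pi$ is $\psi$-generic, it is a direct summand of $\cInd_{U(F)}^{G(F)}\psi$.
\end{prop}

\begin{proof}
We first show, by induction on $|Q|$, that $\pi^K$ is projective over $k[Q]$ whenever $Q\subset G(F)$ is a finite $\ell$-subgroup normalizing an open pro-$p$ subgroup $K$. Let $Q\ne1$ act by conjugation. The matrix coefficients of $\pi$ have compact support. So by Lemma \ref{torsion} there is an element $z$, central in $G(F)^Q$, such that $[KzK]$ kills $\pi^K$. The element $1-[Kz^{-1}K][KzK]$ lies in the kernel of \eqref{Br}, and acts on $\pi^K$ as the identity. By Higman's criterion $\pi^K$ is a direct summand of $\bigoplus_{Q'\subsetneq Q}\Ind_{Q'}^Q\pi^K$, and the claim follows.

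Consequently $\pi$ is projective over every compact open subgroup. Tensoring $\pi$ with the chain complex of the building, we see that it has finite projective dimension. By \cite{DHKM1} it has a finite resolution by finitely generated projective representations. Put $\mathbb{D}\pi=R\Hom_{G(F)}(\pi,C_c^\infty(G(F)))$, so that $\mathbb{D}\mathbb{D}\pi=\pi$.

For a proper parabolic subgroup $P=MU_P$, the Jacquet module of $\mathbb{D}\pi$ is
\[ R\Hom_{G(F)}\bigl(\pi,\Ind_{P(F)}^{G(F)}C_c^\infty(M(F))\bigr)=0, \]
by Frobenius reciprocity. Let $j$ be maximal with $\pi'=H^j(\mathbb{D}\pi)\ne0$. Then $\pi'$ is cuspidal, so it has a non-zero map to $C_c^\infty(G(F))$. This gives $H^{-j}(\mathbb{D}\mathbb{D}\pi)\neq0$. Hence $j=0$ and $\pi$ is projective. So is $\pi^\vee$, and therefore $\pi$ is injective.

If $\pi$ is $\psi$-generic, then $\pi^\vee$ is a quotient of $\cInd\psi^{-1}$, hence a summand, and hence $\psi^{-1}$-generic. Exchanging $\pi$ and $\pi^\vee$ gives the last claim.
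\end{proof}

\begin{lemma}\label{reduce}
Let $\pi$ be an irreducible generic supercuspidal $\Qbar_\ell$-representation of $G(F)$, and suppose that $\Lss(\pi)$ is not irreducible. Then there is an irreducible generic cuspidal $k$-representation $\bar\pi$ such that $\Ad\circ\Lss(\bar\pi)$ has a trivial constituent.
\end{lemma}

\begin{proof}
The Whittaker model of $\pi$ lies in $\cInd\psi$. The functions in it with values in $\overline{\ZZ}_\ell$ form a stable lattice, whose reduction is a non-zero admissible cuspidal subrepresentation of $\cInd\bar\psi$. It has finite length. Let $\bar\pi$ be an irreducible subrepresentation. By \eqref{exc}, and since $\ell>n$, the representation $\Ad\circ\Lss(\bar\pi)$ has the same constituents as the reduction of $\Ad\circ\Lss(\pi)$.
\end{proof}

\section{Proof of Theorem \ref{modl}}\label{S:modl}

We return to the setting of \S\ref{SS:hecke}. Let $\pi$ be as in Theorem \ref{modl}, and let $A$ be the corresponding sheaf on $\Bun_G$. By Propositions \ref{flat} and \ref{proj},
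\[ c_A=0. \]
For a representation $V$ of $(\LG)^I$ put
\[ H(V)=R\Hom(A,T_VA). \]
This is a complex of smooth $W^I$-modules, with finite-dimensional cohomology groups $H^j(V)$. Since $\pi$ is projective, $H(V)$ is obtained by applying the exact functor $\Hom_{G(F)}(\pi,-)$ to the stalk of $T_VA$ at the trivial bundle. In particular $H(\one)=k$. For $V=\g\boxtimes\g$, that stalk is the cohomology of a proper Schubert variety of dimension $D$, with coefficients in degrees $[-D,0]$. Hence
\begin{equation}\label{ampl}
H(\g\boxtimes\g)\ \text{lies in degrees}\ [-D,2D].
\end{equation}

\subsection{The tautological parameter}\label{SS:taut}
Let $\CT$ be the category whose objects are the tensor powers $V$ of $\g$, and whose morphisms $T_VA\to T_{V'}A$ are generated by homomorphisms of representations and by elements of $W$ acting on one tensor factor. By \eqref{fusion}, $\CT$ is a rigid symmetric monoidal $k$-linear category, and $\End(\one)=k$. So we may compute in $\CT$ by the usual rules of tensor algebra. Each $w\in W$ acts on $\g\in\CT$ by a Lie algebra automorphism $\phi(w)$.

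Let $\bar\phi$ be the semisimplification of the linear representation $\Ad\circ\Lss(\pi)$, and let $d_0$ be the multiplicity of the trivial representation in it. We must show that $d_0=0$. By \eqref{exc}, $\tr\phi(b)=\tr\bar\phi(b)$ for all $b\in k[W]$. As $\Lambda^{n+1}\g=0$, the Cayley--Hamilton identity holds in $\CT$. Hence
\begin{equation}\label{CH}
\bar\phi(b)=0\ \Longrightarrow\ \phi(b)^n=0.
\end{equation}

The image of $\bar\phi$ is a finite solvable group, and its order is prime to $\ell$. Indeed $\bar\phi$ lifts to characteristic $0$ by the Fong--Swan theorem. As $\ell>2n+1$, the Sylow $\ell$-subgroup of the image is then normal \cite{FT}, and so it acts trivially in $\bar\phi$.

Let $I'$ be the kernel of the $\ell$-adic tame character of inertia, and put $K=I'\cap\ker\bar\phi$. The pro-order of $K$ is prime to $\ell$, so $\phi$ is trivial on $K$ by \eqref{CH}. In $\overline{W}=W/K$ the inertia subgroup is a direct product $(I'/K)\times\ZZ_\ell$. Let $\gamma_2$ be a generator of $\ZZ_\ell$. Let $\gamma_1$ be the smallest positive power of a Frobenius element that lies in $\ker\bar\phi$; its degree is prime to $\ell$. Because $q\equiv1\pmod\ell$,
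\begin{equation}\label{central}
\gamma_1\ \text{and}\ \gamma_2\ \text{are central in}\ \overline{W}/\ell\ZZ_\ell.
\end{equation}
By \eqref{CH} we have $\phi(\gamma_i)^\ell=1$. So $\phi$ factors through a central extension by $(\ZZ/\ell)^2$ of a group $\Gamma$ of order prime to $\ell$. Such an extension is a product $\Gamma\times(\ZZ/\ell)^2$. Put
\[ p_0=\frac1{|\Gamma|}\sum_{g\in\Gamma}\phi(g),\qquad X_i=\log\phi(\gamma_i)\quad(i=1,2), \]
the logarithm being truncated in degree $n$. Then $\tr p_0=d_0$ in $k$. The $X_i$ are nilpotent derivations of $\g$, commuting with $\phi(W)$. As $\ker\partial=\ad\g$, we have $X_i=\ad x_i$ for morphisms $x_i:\one\to\g$ of $\CT$. These are $W$-invariant elements of $H^0(\g)$. We need them to be invariant in the derived sense.

\begin{lemma}\label{derived}
Each $x_i$ lies in the image of $H^0(W,H(\g))\to H^0(\g)$.
\end{lemma}

\begin{proof}
Regard $M=H(\g\boxtimes\g)$ as a complex of $\overline{W}\times W$-modules. Write $k[[\ZZ_\ell]]=k[[z]]$, with $z=\gamma_2-1$. The ideals $(z^j)$ are free of rank one and normalized by $\overline{W}$. So $M^{(j)}=\Hom_{k[[z]]}((z^j),M)$ is again a complex of $\overline{W}\times W$-modules, with the same underlying complex as $M$. The natural map $M^{(j)}\to M^{(j+n)}$ is multiplication by $z^n$, which is zero on cohomology by \eqref{CH}. By \eqref{ampl}, a composite of $3D+1$ such maps is zero in the derived category. As $\ell>n(3D+1)$, the map $M\to M^{(\ell)}$ is zero.

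The fibre of this map is $M'=R\Gamma(\ell\ZZ_\ell,M)$, so $M'\to M$ has a section. By \eqref{central}, the element $\log\gamma_i$, acting through the first factor, is a $W\times W$-equivariant endomorphism of $M'$. We obtain an equivariant endomorphism of $M$ which induces $X_i\otimes1$ on cohomology. Apply it to the class $\eta\in H^0(W,M)$, where $W$ acts diagonally, and project from $\g\otimes\g=\End\g$ to $\ad\g$. The result lifts $x_i$.
\end{proof}

\subsection{Differentiating relations}
Let $u:W\to\ZZ/\ell$ be the degree modulo $\ell$. On $H(\g\boxtimes V)$ we single out the action of $W$ through the first factor $\g$, which we place on the leg $0$. The notation $(\cdot)_{hW}$ will refer to this action.

\begin{prop}\label{diff}
Let $V$ be a tensor power of $\g$.

(a) For every $y\in H^0(V)$, the image of $\rho(y)$ in $H^0(H(\g\boxtimes V)_{hW})$ is zero.

(b) Let $f:\g\otimes\g\to V$ be a homomorphism of representations, and let $\sum b_ww\in k[W]$. Suppose that
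\[ \sum_w b_w\,f\circ(\phi(w)\otimes1)\circ\eta=0\quad\text{in }H^0(V). \]
Let $\lambda$ be a linear form on $H^0(\g\boxtimes V)$ that is invariant for the action of $W$ on the leg $0$. Then
\[ \sum_w b_w\,u(w)\,\lambda\bigl((1\otimes f)\circ(1\otimes\phi(w)\otimes1)\circ\rho_1\circ\eta\bigr)=0. \]
\end{prop}

\begin{proof}
For $B\in D(\Bun_G)$, the equivariant morphism $c_B$ is the same as a morphism $B\to(T_\g B)_{hW}$. Let $J(B)$ be its fibre. Then $J$ is an exact $k$-linear functor.

Now let $V$ have one or two legs, as in Proposition \ref{leibniz}. By Poincar\'e duality on the leg $0$, the morphism $\Gys_i(\rho_i)$ induces $\iota\circ\rho_i$. So the right side of \eqref{E:leibniz} induces
\[ \alpha_V=\sum_i\iota\circ\rho_i:\ H(V)\longrightarrow H(\g\boxtimes V)_{hW}. \]
This morphism is $W^I$-equivariant, because $\rho_i$ is equivariant when the leg $0$ moves with the leg $i$, while $\iota$ is invariant on the leg $0$. Let $\widetilde H(V)$ be the fibre of $\alpha_V$.

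By Lemma \ref{ext}(a), the spaces of morphisms $\CS_{\one\boxtimes V}\to\CS_{\g\boxtimes V'}[2]$ are discrete. The homotopy expressing \eqref{E:leibniz} is therefore unique up to contractible choice. In particular it is natural in $V$ and compatible with merging legs. Evaluated on $A$, the two terms of $[c,V]$ are $c_{T_VA}$ and $T_V(c_A)$. Fix a null-homotopy of $c_A$. We obtain a natural homotopy between $\alpha_V$ and composition with $c_{T_VA}$, and hence isomorphisms
\begin{equation}\label{jet}
R\Hom(A,J(T_VA))\cong\widetilde H(V).
\end{equation}
They are $W^I$-equivariant, natural in $V$ and compatible with merging legs.

(a) By naturality of $c$, we have $\alpha_V(y)=c_{T_VA}\circ y=T_\g(y)\circ c_A=0$.

(b) Consider the morphism
\[ \Theta=\sum_wb_w\,f\circ(w,1)\circ\eta:\ \widetilde H(\one)\longrightarrow\widetilde H(V), \]
formed by passing through $\widetilde H(\g\boxtimes\g)$. Under \eqref{jet} it is obtained by applying $J$ to the zero morphism $A\to T_VA$. So $\Theta=0$. As $\alpha_\one$ is identically zero, there is an element $(1,0)\in H^0\widetilde H(\one)$. We shall compute $\Theta(1,0)$.

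The definitions of $\widetilde H$, $\Theta$ and $(1,0)$ make sense with the functor $H$ replaced by $\tau^{\le0}H$ or by $H^0$, compatibly with the maps $H\leftarrow\tau^{\le0}H\to H^0$. For any complex $M$ of $W$-modules, the map
\[ H^{-1}\bigl((\tau^{\le0}M)_{hW}\bigr)\longrightarrow H^{-1}(M_{hW}) \]
is injective, because $(\tau^{\ge1}M)_{hW}$ lies in degrees $\ge-1$. By the five lemma, the group $H^0\widetilde H(V)$ formed with $\tau^{\le0}H$ injects into the one formed with $H$. So $\Theta(1,0)=0$ for $\tau^{\le0}H$, and therefore also for $H^0$.

For $H^0$ we are dealing with ordinary finite-dimensional $W$-modules. An element of $H^0\widetilde H(V)$ is then represented by a pair $(y,h)$, where $y\in H^0(V)$ and $h$ is a $1$-chain of $W$ with coefficients in $H^0(\g\boxtimes V)$ and boundary $\rho(y)$. The value of $h$ on a continuous $1$-cocycle with coefficients in the dual module depends only on the element represented. By the description of the equivariance of $\alpha_{\g\boxtimes\g}$, the element $(w,1)$ acts by
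\[ (y,h)\longmapsto\bigl(w_1y,\ w_1h+[w]\otimes w_1\rho_1y\bigr). \]
Here $w_i$ denotes the action of $w$ on the leg $i$, and $[w]\otimes y'$ is the chain with boundary $(w_0-1)y'$. Thus $\Theta(1,0)$ is represented by the chain $\sum_wb_w\,[w]\otimes(1\otimes f)w_1\rho_1\eta$. Evaluating it on the cocycle $w\mapsto u(w)\lambda$ gives (b).
\end{proof}

\subsection{End of the proof}

\emph{Step 1: $X_1$ and $X_2$ act as zero on $H^0(\g)$.} By Lemma \ref{derived} and duality, contraction with $x_i$ is a $W$-equivariant morphism $T_\g A\to A$ in the derived category. Apply $T_\g$ on a second leg. We obtain a morphism $H(\g\boxtimes\g)\to H(\g)$ which is invariant on the leg $0$, and so factors through $\iota$. For $y\in H^0(\g)$ it sends $\rho(y)$ to $X_iy$. By Proposition \ref{diff}(a), $X_iy=0$.

\medskip

\emph{Step 2: $X_1=X_2=0$ in $\CT$.} For an endomorphism $Y$ of $\g$ in $\CT$, put
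\[ y(Y)=(1\otimes\varepsilon)\circ(1\otimes Y\otimes1)\circ\rho_1\circ\eta=\sum_a\tr(Y\circ\ad e_a)\,e^a\ \in H^0(\g). \]
Thus $y(X_i)=x_i$. By Step 1, $W$ acts on $H^0(\g)$ through $\Gamma$. So the invariant linear forms on $H^0(\g)$ are exactly those that factor through $p_0$.

The trace $\tr\phi(w)$ is a scalar. We may therefore apply Proposition \ref{diff}(b) with $f=\varepsilon$ to the element $w-n^{-1}\tr\phi(w)\cdot1$ of $k[W]$. This gives $u(w)\,p_0\,y(\phi(w))=0$. Taking $w=\gamma_1^i\gamma_2^j$, we get
\[ p_0\,y\bigl(\exp(iX_1+jX_2)\bigr)=0\qquad\text{for all }i\in\mathbb{F}_\ell^\times,\ j\in\mathbb{F}_\ell. \]
The left side is a polynomial in $(i,j)$ of degree less than $2n<\ell-1$, so all its coefficients vanish. The linear terms give $p_0x_1=p_0x_2=0$. Since the $x_i$ are $\Gamma$-invariant, they are zero.

\medskip

\emph{Step 3: $d_0=0$.} By Step 2, $\phi$ factors through $\Gamma$. In particular $\phi(\gamma_1)=1$, and we may apply Proposition \ref{diff}(b) to $\gamma_1-1$, with $f$ the identity of $\g\otimes\g$. For $\lambda$ take $p_0\otimes1\otimes1$ followed by the form
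\[ \g\otimes\g\otimes\g\longrightarrow\one,\qquad v\otimes v'\otimes v''\longmapsto\langle[v,v'],v''\rangle. \]
This is a map $H^0(\g^{\otimes3})\to H^0(\one)=k$, invariant on the leg $0$. As $u(\gamma_1)\neq0$, we conclude that
\[ 0=\lambda(\rho_1\eta)=\sum_{a}\tr\bigl(\ad(p_0e^a)\circ\ad e_a\bigr)=\tr p_0=d_0\quad\text{in }k. \]
Since $0\le d_0\le n<\ell$, we have $d_0=0$. This completes the proof of Theorem \ref{modl}. \qed

\medskip

Combining this with Lemma \ref{reduce} and the independence of $\ell$ of $\Lss$ \cite[Theorem 1.1]{Sch}, we obtain:

\begin{cor}\label{bigq}
Theorem \ref{main} holds for $G$ if $q-1$ has a prime factor $\ell>\ell_\Phi$.
\end{cor}

\section{Proof of Theorem \ref{main}: Base change}\label{S:BC}

Now let $q$ be arbitrary. Choose a prime $r>\ell_\Phi$ not dividing $p(q^N-1)$. Let $E/F$ be the unramified extension of degree $r$, and $\sigma$ a generator of its Galois group.

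If $\ell$ is a prime factor of $(q^r-1)/(q-1)$, then $q$ has order $r$ modulo $\ell$, and so $\ell>r$. By Corollary \ref{bigq}, \emph{Theorem \ref{main} holds for $G_E$}. On the other hand $q^r\equiv q\pmod r$. By Lemma \ref{torsion}, $G(E)$ has no element of order $r$; that is, $r$ is banal for $G(E)$.

\subsection{Tate cohomology}
In this section $k=\Fbar_r$. For a $k[\sigma]$-module $M$ put
\[ \Tate(M)=M^\sigma/(1+\sigma+\dots+\sigma^{r-1})M. \]
This functor is exact in the middle and commutes with filtered colimits. An irreducible $k$-representation $\Pi$ of $G(E)$ whose class is fixed by $\sigma$ extends uniquely to $G(E)\rtimes\langle\sigma\rangle$, and $\Tate(\Pi)$ is a representation of $G(F)$. We need the following two results.

\begin{itemize}
\item (Feng \cite[Theorem 9.1.1, Example 9.1.2]{Fe}; see also \cite[\S1.4]{CF}.) If $\pi$ is an irreducible subquotient of $\Tate(\Pi)$, then $\Lss(\Pi)$ is the semisimplification of $\Lss(\pi)|_{W_E}$, up to a twist by the Frobenius of $k$.
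\item (\cite[\S 4]{DHKM2}.) As $r$ is banal, every irreducible cuspidal $k$-representation of $G(E)$, or of one of its Levi subgroups, is the reduction of a lattice in an irreducible supercuspidal $\Qbar_r$-representation.
\end{itemize}

Let $\Pi$ be any smooth representation of $G(E)\rtimes\langle\sigma\rangle$. Consider a $\sigma$-stable pro-$p$ subgroup and a $\sigma$-invariant character of it. The corresponding idempotent acts on $\Tate(\Pi)$ through its image under \eqref{Br}, which is the idempotent of the restricted character. Hence
\begin{equation}\label{TateK}
\Tate(\Pi^K)=\Tate(\Pi)^{K^\sigma}
\end{equation}
for a $\sigma$-stable open pro-$p$ subgroup $K$. Extend $\psi$ to the $\sigma$-invariant generic character $\psi_E=\psi_0\circ r^{-1}\mathrm{Tr}_{E/F}\circ\chi$ of $U(E)$. As $U(E)$ is a union of $\sigma$-stable pro-$p$ groups, we get in the same way
\begin{equation}\label{TateU}
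\Tate(\Pi_{U(E),\psi_E})=\Tate(\Pi)_{U(F),\psi}.
\end{equation}

\begin{prop}\label{BC}
Let $\pi$ be an irreducible generic cuspidal $k$-representation of $G(F)$. Then $\pi$ is a subquotient of $\Tate(\Pi)$ for an irreducible $\sigma$-fixed $k$-representation $\Pi$ of $G(E)$ which is generic and cuspidal.
\end{prop}

\begin{proof}
Choose $K$ as above with $\pi^{K^\sigma}\neq0$, and put $\CH=\CH(G(E),K)$. By \eqref{Br}, $\Tate(\CH)=\CH(G(F),K^\sigma)$. Let $\mathcal{Z}$ be the ring of $\sigma$-invariants of the center of $\CH$. By \cite{DHKM1} it is noetherian, and $\CH$ is finite over it. The simple $\Tate(\CH)$-module $\pi^{K^\sigma}$ is killed by a maximal ideal $\mathfrak m\subset\mathcal{Z}$. By the Artin--Rees lemma, the kernel of $\Tate(\CH)\to\Tate(\CH/\mathfrak m^j\CH)$ lies in $\mathfrak m\Tate(\CH)$ for large $j$. So $\pi^{K^\sigma}$ is a subquotient of $\Tate(\CH/\mathfrak m^j\CH)$, and hence of the Tate cohomology of a simple $\CH\rtimes\langle\sigma\rangle$-module. This module is simple over $\CH$, for otherwise it would be free over $k[\sigma]$. It is therefore $\Pi^K$ for an irreducible $\sigma$-fixed $\Pi$.

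By \eqref{TateK}, $\pi$ is a subquotient of $\Tate(\Pi)$. By Proposition \ref{proj} it is even a direct summand. By \eqref{TateU}, $\Pi$ is generic.

Suppose $\Pi$ is not cuspidal. Let $P=MU_P$ be a proper standard parabolic subgroup, minimal among those for which the Jacquet module of $\Pi$ is non-zero. It is defined over $F$, since $r$ is prime to the degree of the splitting field of $G$. The constituents of this Jacquet module are cuspidal, and by the geometric lemma there are at most $N<r$ of them. So each is fixed by $\sigma$, and a simple $M(E)\rtimes\langle\sigma\rangle$-quotient $\Sigma$ is irreducible over $M(E)$. We obtain a $\sigma$-equivariant embedding
\[ \Pi\hookrightarrow\Ind_{P(E)}^{G(E)}\Sigma. \]
Since $\Sigma$ lifts to characteristic $0$, its Whittaker coinvariants have dimension at most $1$. The same is then true of the induced representation, by the Bruhat filtration \cite{Ro}. So the embedding is an isomorphism on Whittaker coinvariants. By \eqref{TateU}, so is the map
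\[ \Tate(\Pi)\longrightarrow\Tate\bigl(\Ind_{P(E)}^{G(E)}\Sigma\bigr)=\Ind_{P(F)}^{G(F)}\Tate(\Sigma). \]
Here the equality is given by restriction to the $\sigma$-fixed points of the flag variety \cite[\S 3]{TV}. This map is therefore non-zero on the generic summand $\pi$, which contradicts the cuspidality of $\pi$.
\end{proof}

\subsection{Irreducible parameters modulo $r$}

\begin{lemma}\label{order}
Let $\varphi:W_E\to\LG(\Qbar_r)$ be an irreducible semisimple parameter. Then the image $\Gamma$ of $\Ad\circ\varphi$ is finite of order prime to $r$. Consequently the reduction of $\Ad\circ\varphi$ has no trivial constituent.
\end{lemma}

\begin{proof}
Inertia has finite image, and a power of Frobenius is central in $\Gamma$. As $\Gamma$ has finite centralizer in $\hG$, it is finite. Since $r>2n+1$, its Sylow $r$-subgroup $Q$ is normal \cite{FT}. It lies in the adjoint group $\hG$, because $r\nmid N$. Suppose $Q\ne1$, and let $S\supset Q$ be the torus of \S\ref{SS:torsion}. Then $\Gamma$ acts on $X_*(S)$ through a group of order dividing $N$.

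Frobenius acts on the intersection of $Q$ with the image of inertia by raising to the power $q^{\pm r}$. Since $q^{rN}\not\equiv1\pmod r$, this intersection is trivial. As $\Gamma$ is abelian modulo inertia, $Q$ is central in $\Gamma$. So $X_*(S)/r$ has a non-zero $\Gamma$-invariant. The same then holds for $X_*(S)$, and for $\mathrm{Lie}(S)\subset\g$. This contradicts the irreducibility of $\varphi$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\pi$ be an irreducible generic supercuspidal representation of $G(F)$, and suppose that $\Lss(\pi)$ is not irreducible. By \cite{Sch} we may take coefficients in $\Qbar_r$. Let $\bar\pi$ be the $k$-representation given by Lemma \ref{reduce}, and let $\Pi$ be attached to $\bar\pi$ by Proposition \ref{BC}. By Feng's theorem, $\Ad\circ\Lss(\Pi)$ has a trivial constituent.

Lift $\Pi$ to an irreducible supercuspidal $\Qbar_r$-representation $\widetilde\Pi$ of $G(E)$. The functor of Whittaker coinvariants is exact on $\overline{\ZZ}_r$-representations, so $\widetilde\Pi$ is generic. Theorem \ref{main} holds for $G_E$, so $\Lss(\widetilde\Pi)$ is irreducible. By Lemma \ref{order}, $\Ad\circ\Lss(\Pi)$ has no trivial constituent. This contradiction proves the theorem. \qed

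\subsection{Proof of the corollaries}\label{SS:cor}
Let $G$ again be any quasi-split group.

\begin{proof}[Proof of Corollary \ref{corlocal}]
(i) Finiteness follows as in Lemma \ref{order}. If $\Ad\circ\Lss(\pi)$ were unramified, its image would be cyclic. But an automorphism of finite order of a non-zero semisimple Lie algebra always has a non-zero fixed vector.

(ii) The cuspidal support $(M,\tau)$ of $\pi$ is generic \cite{Ro}. So $\Lss(\tau)$ is irreducible in ${}^LM$, and $\Lss(\pi)$ is its composite with ${}^LM\to\LG$.

(iii) Here $\Lss(\tau)$ is unramified. By (i), $M$ is a torus, and then $\tau$ is an unramified character.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corglobal}]
By local-global compatibility \cite{GLa, LH} and Theorem \ref{main}, the global parameter is irreducible already on one decomposition group. An irreducible global parameter is pure at every place (\cite[Lemma 11.4]{ST}; see \cite[\S 3]{GHS}). At an unramified place this says that the Satake parameter is bounded.
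\end{proof}

\section{Questions}\label{S:questions}

Hamann, Hansen and Scholze \cite{HHS} conjecture that a $\Qbar_\ell$-sheaf on $\Bun_G$ all of whose geometric constant terms vanish is supported on irreducible parameters. Theorem \ref{main} gives this for the sheaves attached to generic supercuspidal representations. In \S\ref{S:modl}, genericity was used only through the equality $c_A=0$. It was needed again in Proposition \ref{BC}.

\begin{question}
Is the vanishing of all geometric constant terms preserved by base change of large prime degree, and by reduction modulo a large prime dividing $q-1$?
\end{question}

Theorem \ref{main} shows that $\Lss$ maps $\psi$-generic supercuspidal representations to irreducible parameters. This map should be a bijection. Results towards surjectivity are proved in \cite{BHT, CF} when $p$ does not divide the order of the Weyl group. Our method only moves a parameter infinitesimally, and leaves its restriction to wild inertia untouched.

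\begin{question}
For small $p$, is every irreducible parameter the parameter of exactly one $\psi$-generic representation?
\end{question}

\end{document}
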